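# Generic conservative diffeomorphisms with positive entropy are Bernoulli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila, Crovisier and Wilkinson proved that a $C^1$-generic volume-preserving diffeomorphism with positive metric entropy is ergodic and weakly mixing. They asked whether it is Bernoulli, or at least mixing. We prove that it is Bernoulli, and that it is stable in Ornstein's $\bar d$ sense under all conservative $C^1$ perturbations. We also prove that a $C^1$-generic symplectomorphism with positive metric entropy has the Kolmogorov property.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, scaled to have diameter at most $1$. Let $m$ be its normalized volume, and let $\mathcal D=\mathrm{Diff}^1_m(M)$. A map $f\in\mathcal D$ is *nonuniformly Anosov* if there are a dominated splitting $TM=E\oplus F$ and $\chi>0$ such that, almost everywhere, the Lyapunov exponents along $E$ are at least $\chi$ and those along $F$ are at most $-\chi$.

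### Previous results

Building on work of Mañé, Bochi, Bochi–Viana and Avila–Bochi, Avila, Crovisier and Wilkinson [ACW1, Theorem B] proved a dichotomy for generic $f\in\mathcal D$: either all Lyapunov exponents vanish almost everywhere, or $f$ is nonuniformly Anosov and ergodic. In the second case they also obtained weak mixing [ACW1, Corollary 2]. Their Question 3 asks whether these maps are Bernoulli, or at least mixing. They note that generic mixing is open even among Anosov diffeomorphisms.

For generic symplectomorphisms, positive entropy implies partial hyperbolicity and ergodicity [ABW, ACW2].

To my knowledge, mixing of the volume has not previously been proved in either generic setting. The Bernoulli property is known for many $C^{1+\alpha}$ systems; see for example [Bow, P, BMVW, DKR]. Those results use Hölder continuity of the derivative, which fails for $C^1$-generic maps.

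### New results

For homeomorphisms $f,g$ of $M$ with invariant probabilities $\mu,\nu$, put
$$
D\big((f,\mu),(g,\nu)\big)=\inf_\lambda\int \operatorname{dist}(x,y)\,d\lambda(x,y).
$$
The infimum is over *joinings*, that is, $(f\times g)$-invariant probabilities with marginals $\mu$ and $\nu$. This is the metric version of Ornstein's $\bar d$ distance (see [OW]). It satisfies the triangle inequality.

**Theorem 1.** *For every $f$ in a residual subset of $\mathcal D$, one of the following holds.*

1. *All Lyapunov exponents of $f$ vanish almost everywhere.*
2. *The map $f$ is nonuniformly Anosov, $(f,m)$ is isomorphic to a Bernoulli shift, and*
$$D\big((g,m),(f,m)\big)\to0\quad\text{as } g\to f \text{ in }\mathcal D.$$

This answers Question 3 of [ACW1] in its strong form. A generic map with positive entropy is therefore mixing of all orders and has countable Lebesgue spectrum. By Ornstein's theorem, its entropy determines its isomorphism class.

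The perturbations $g$ in the stability statement need not be ergodic. Since joinings are invariant, stability gives control of correlations that is uniform in time: for continuous $u,v$,
$$
\sup_{n\in\mathbb Z}\Big|\int u\cdot v\circ g^n\,dm-\int u\cdot v\circ f^n\,dm\Big|\to0\quad\text{as }g\to f .
$$

Theorem 1 comes from an estimate that involves no genericity. Write $\mathfrak m(B)=\|B^{-1}\|^{-1}$. If $T\in\mathcal D$ has a dominated splitting $E\oplus F$ and $\kappa>0$, set
$$
a_T=\log\mathfrak m(DT|E),\qquad b_T=\log\|DT|F\|,
$$
$$
\beta_\kappa(T)=\frac1\kappa\int\big[(2\kappa-a_T)^++(b_T+2\kappa)^+\big]\,dm .
$$
Write $m_A$ for the normalized restriction of $m$ to $A$.

**Theorem 2.** *Let $g\in\mathcal D$ have a dominated splitting, and let $L\ge1$ be such that $a_{g^L}>b_{g^L}$ everywhere. Let $A$ be a $g$-invariant set of positive volume such that $(g,m_A)$ is Bernoulli. Then for every $\kappa>0$,*
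$$
\limsup_{g'\to g\text{ in }\mathcal D}D\big((g',m),(g,m_A)\big)\le 1-m(A)+2\beta_\kappa(g^L).
$$

Generic non-Anosov symplectomorphisms have zero exponents, so they need a different argument.

**Theorem 3.** *Let $(M,\omega)$ be a closed connected symplectic manifold. For a generic $f\in\mathrm{Diff}^1_\omega(M)$, either all Lyapunov exponents vanish almost everywhere, or $f$ has the Kolmogorov property for the symplectic volume. A generic Anosov symplectomorphism is Bernoulli.*

We do not settle generic ergodicity in the zero-entropy case, or the Bernoulli property for generic non-Anosov symplectomorphisms.

### Method

Bernoulli processes are *finitely determined*: closeness in distribution and in entropy implies closeness in $\bar d$. Using this to prove stability is an idea of Ornstein and Weiss [OW]. For recent work relating $\bar d$ to equilibrium measures, see [Au, CK].

The obstacle here is that the known smooth approximations $g$ of a generic map are Bernoulli only on a set of volume $1-\varepsilon$. The entropy tolerance in finite determination depends on $g$, and may be far smaller than $\varepsilon$. Continuity of entropy is therefore not enough.

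We prove a volume bound for itineraries that are prescribed only on some time blocks (Lemma 5). Its error is independent of the proportion of unprescribed blocks. This lets us replace the bad blocks of a perturbed itinerary by random words, with an arbitrarily small error in entropy.

## 2. Results used for Theorems 1 and 2

A *process* is a shift-invariant probability on $\mathcal A^{\mathbb Z}$, with $\mathcal A$ finite. The distance $\bar d(p,q)$ is the minimum of $\lambda\{x_0\ne y_0\}$ over joinings $\lambda$ of $p$ and $q$. It is convex: if $q=\int q_z\,dz$, then $\bar d(q,p)\le\int\bar d(q_z,p)\,dz$.

A process $p$ is *finitely determined* if for every $\gamma>0$ there are $t\ge1$ and $\delta>0$ with the following property. If $q$ is ergodic, $|h(q)-h(p)|<\delta$, and the distributions of words of length $t$ under $p$ and $q$ are at $\ell^1$-distance less than $\delta$, then $\bar d(p,q)<\gamma$.

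We use the following theorems of Ornstein [O]; see also [Sh].

* **(O1)** Every finite partition of a Bernoulli system defines a finitely determined process.
* **(O2)** A $\bar d$-limit of finitely determined processes is finitely determined.
* **(O3)** If an increasing sequence of finite partitions generates the $\sigma$-algebra, and each defines a finitely determined process, then the system is Bernoulli.

From [ACW1] we use the following. For every $f$ in a residual subset of $\mathcal D$, either all exponents vanish almost everywhere, or both of these statements hold.

* **(A1)** The map $f$ is nonuniformly Anosov.
* **(A2)** For every $\varepsilon>0$ there are $C^2$ maps $g\in\mathcal D$, arbitrarily $C^1$-close to $f$, with an invariant set $A$ such that $m(A)>1-\varepsilon$ and $(g,m_A)$ is Bernoulli.

Statement (A1) is part of Theorem B there. Statement (A2) is established in §4.2 there, in the proof of Corollary 2. The set $A$ is a Pesin homoclinic class.

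## 3. Volume estimates

Fix $\kappa>0$ and $T\in\mathcal D$ with a dominated splitting such that $a_T>b_T$ everywhere. For $S$ near $T$, the splitting has a continuation $E_S\oplus F_S$, which converges uniformly to that of $T$ as $S\to T$. In particular $\beta_\kappa(S)$ is continuous in $S$. Put
$$
\varphi_S=\log|\det DS|E_S|,\qquad \varphi_{S,N}=\sum_{i=0}^{N-1}\varphi_S\circ S^i .
$$
Define the compact set
$$
\Lambda_S=\Big\{x:\ \sum_{i=0}^{j-1}b_S(S^ix)\le-\kappa j\ \text{ and }\ \sum_{i=1}^{j}a_S(S^{-i}x)\ge\kappa j\ \text{ for all }j\ge1\Big\}.
$$
If the first condition fails at $x$, some forward Birkhoff average of $(b_S+2\kappa)^+$ exceeds $\kappa$. If the second fails, some backward average of $(2\kappa-a_S)^+$ exceeds $\kappa$. The maximal ergodic inequality gives
$$
m(M\setminus\Lambda_S)\le\beta_\kappa(S).\tag{1}
$$

Let $B_N(x,r)=\{y:\operatorname{dist}(S^ix,S^iy)\le r\text{ for }0\le i\le N\}$.

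The next lemma adapts the Bowen–Ruelle volume lemma (see [Bow]) and Mañé's proof of Pesin's formula [M, ST]. The orbit segments in part (b) are like Liao's quasi-hyperbolic strings. Keeping the Jacobian inside the integral removes any need for bounded distortion.

**Lemma 4.** *There are a neighborhood $\mathcal V_0$ of $T$ and constants $r_0>0$, $C_0\ge1$ such that the following hold for all $S\in\mathcal V_0$.*

*(a) If $N\ge1$ and $Y$ is a Borel set with $\operatorname{diam}S^iY\le r_0$ for $0\le i<N$, then*
$$\int_Ye^{\varphi_{S,N}}\,dm\le C_0.$$

*(b) If $N\ge0$, $x\in\Lambda_S\cap S^{-N}\Lambda_S$ and $0<r\le r_0$, then*
$$\int_{B_N(x,r)}e^{\varphi_{S,N}}\,dm\ge C_0^{-1}r^d.$$

*Proof.* We drop the subscript $S$. The symbol $\asymp$ means equality up to a factor bounded above and below independently of $S$, $N$, the points and the radii.

*Charts.* On $T_xM=E(x)\oplus F(x)$ use the norm $|u+v|=\max(\|u\|,\|v\|)$. It is uniformly equivalent to the Riemannian norm. Choose $\theta>0$ so that, for all $S$ near $T$ and at every point,
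$$
e^a-\theta\ge e^{a-\kappa},\qquad e^b+\theta\le e^{b+\kappa},\qquad e^a-\theta>e^b+\theta.\tag{2}
$$
Let $S_x=\exp_{Sx}^{-1}\circ S\circ\exp_x$. Choose $\rho_0>0$ and $\mathcal V_0$ so that $DS_x(w)-DS(x)$ has norm at most $\theta$ whenever $|w|\le\rho_0$ and $S\in\mathcal V_0$.

Precompose $S_x-DS(x)$ with a $1$-Lipschitz retraction of $T_xM$ onto the box $\{|w|\le\rho_0\}$, and add back $DS(x)$. This gives a map $\hat S_x:T_xM\to T_{Sx}M$ that equals $S_x$ on the box. The difference $\hat S_x-DS(x)$ is bounded and $\theta$-Lipschitz, and $\hat S_x(0)=0$.

If $\zeta=w-w'$ and $\zeta'=\hat S_xw-\hat S_xw'$, their components satisfy
$$
\|\zeta'_E\|\ge e^{a(x)}\|\zeta_E\|-\theta|\zeta|,\qquad
\|\zeta'_F\|\le e^{b(x)}\|\zeta_F\|+\theta|\zeta|.\tag{3}
$$
The same holds for $\zeta'=DS_x(w)\zeta$ when $|w|\le\rho_0$. By (2), if $\zeta$ is a nonzero vector in the cone $\mathcal C=\{\|\zeta_F\|\le\|\zeta_E\|\}$, then so is $\zeta'$.

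*A change of variables.* Fix $x$ and $N$. For $w_0\in T_xM$ define $w_{i+1}=\hat S_{S^ix}w_i$, and write $w_i=u_i+v_i$. For $v\in F(x)$, define
$$
\Psi_v:E(x)\to E(S^Nx),\qquad \Psi_v(u)=u_N\ \text{ when }w_0=u+v .
$$
Invariance of the cone shows that $\Psi_v$ is injective. It differs from the linear isomorphism $DS^N|E(x)$ by a bounded continuous map, so it is surjective by Brouwer's theorem.

For $\rho<\rho_0$, let $\Omega_\rho=\{w_0:|w_i|\le\rho\text{ for }0\le i\le N\}$. We claim that
$$
|\det D\Psi_v(u)|\asymp e^{\varphi_N(y)}\qquad\text{if }u+v\in\Omega_\rho\text{ and }y=\exp_x(u+v).\tag{4}
$$
Let $H_0=D\exp_x(u+v)E(x)$ and $H_N=DS^N(y)H_0$. In the charts at $x$ and $S^Nx$, these planes lie in $\mathcal C$. Hence $|\det D\Psi_v(u)|\asymp|\det DS^N(y)|H_0|$.

If $\rho_0$ and $\mathcal V_0$ are small, then $H_0$ and $H_N$ are graphs of linear maps $E\to F$ of norm at most $2$, at $y$ and $S^Ny$ respectively. The projection onto $E$ along $F$ therefore has Jacobian $\asymp1$ on both planes. This projection commutes with $DS^N(y)$, which proves (4).

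By Fubini's theorem and (4),
$$
\int_{\exp_x\Omega_\rho}e^{\varphi_N}dm\asymp\int_{\|v\|\le\rho}\operatorname{vol}\big(\Psi_v\{u:u+v\in\Omega_\rho\}\big)\,dv.\tag{5}
$$

*Proof of (a).* Each image in (5) lies in the $\rho$-ball of $E(S^Nx)$, so (5) is uniformly bounded. Take $x\in Y$. The maps in $\mathcal V_0$ are uniformly Lipschitz, so $S^NY$ also has small diameter. Thus $Y\subset\exp_x\Omega_{\rho_0/2}$ if $r_0$ is small enough.

*Proof of (b).* We show that each image in (5) is the whole $\rho$-ball. Since $\Psi_v$ is onto, it suffices to show that $\|v_0\|\le\rho$ and $\|u_N\|\le\rho$ imply $|w_i|\le\rho$ for all $0\le i\le N$. We apply (3) with $w'=0$.

If $w_i\in\mathcal C$, then all later $w_j$ lie in $\mathcal C$. Since $S^Nx\in\Lambda$,
$$
\rho\ge\|u_N\|\ge\exp\Big(\sum_{j=i}^{N-1}(a(S^jx)-\kappa)\Big)\|u_i\|\ge\|u_i\|=|w_i|.
$$
If $w_i\notin\mathcal C$, then no earlier $w_j$ lies in $\mathcal C$. Since $x\in\Lambda$,
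$$
|w_i|=\|v_i\|\le\exp\Big(\sum_{j=0}^{i-1}(b(S^jx)+\kappa)\Big)\|v_0\|\le\rho .
$$
So (5) is $\asymp\rho^d$. Finally, $\exp_x\Omega_{r/2}\subset B_N(x,r)$. ∎

The following is the main estimate. The scale $r_0$ does not depend on $\eta$, and the constant $C_\eta$ does not depend on $n$.

**Lemma 5 (itineraries with gaps).** *For every $\eta>0$ there are a neighborhood $\mathcal V_\eta\subset\mathcal V_0$ of $T$ and $C_\eta\ge1$ with the following property. Let $S\in\mathcal V_\eta$, $n,k\ge1$, $s\in\mathbb R$ and $J\subset\{0,\dots,k-1\}$. For $j\in J$, let $Y_j\subset\Lambda_S\cap S^{-n}\Lambda_S$ be a Borel set such that*
$$
\operatorname{diam}S^iY_j\le r_0\quad(0\le i<n),\qquad \varphi_{S,n}\ge s\ \text{ on }Y_j.
$$
*Then*
$$
m\Big(\bigcap_{j\in J}S^{-jn}Y_j\Big)\le C_\eta^{\,k}\,e^{2\eta kn}\,e^{-s|J|}.
$$

*Proof.* Choose $r\le\min(1,r_0/4)$ and $\mathcal V_\eta$ so that $|\varphi_S(y)-\varphi_S(z)|\le\eta$ whenever $S\in\mathcal V_\eta$ and $\operatorname{dist}(y,z)\le2r$. Put $C_\eta=C_0r^{-d}$.

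For $\ell\ge0$, take a maximal set $Z_\ell\subset\Lambda_S\cap S^{-\ell}\Lambda_S$ such that $z'\notin B_\ell(z,2r)$ for distinct $z,z'\in Z_\ell$. The balls $B_\ell(z,2r)$ cover $\Lambda_S\cap S^{-\ell}\Lambda_S$, and the balls $B_\ell(z,r)$ are disjoint. By Lemma 4(b),
$$
\sup_{B_\ell(z,2r)}e^{-\varphi_{S,\ell}}\le e^{\eta\ell}e^{-\varphi_{S,\ell}(z)}\le C_\eta e^{2\eta\ell}\,m(B_\ell(z,r)).
$$
Summing over $z$ gives
$$
\sum_{z\in Z_\ell}\ \sup_{B_\ell(z,2r)}e^{-\varphi_{S,\ell}}\le C_\eta e^{2\eta\ell}.\tag{6}
$$

The lemma is trivial for $J=\emptyset$. Otherwise write $J=\{j_1<\dots<j_q\}$. By invariance of $m$ we may assume $j_1=0$. The gaps between the prescribed blocks have lengths $\ell_i=(j_{i+1}-j_i-1)n$, for $1\le i<q$.

Let $x$ belong to the intersection. Each gap begins where a prescribed block ends, and ends where the next one begins. Therefore
$$S^{(j_i+1)n}x\in\Lambda_S\cap S^{-\ell_i}\Lambda_S,$$
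and this point lies in $B_{\ell_i}(z_i,2r)$ for some $z_i\in Z_{\ell_i}$.

Fix $(z_1,\dots,z_{q-1})$, and let $Y$ be the set of points of the intersection that are compatible with this choice. With $N=(j_q+1)n$, we have $\operatorname{diam}S^iY\le r_0$ for all $0\le i<N$. Splitting $\varphi_{S,N}$ into blocks and gaps, Lemma 4(a) gives
$$
m(Y)\le C_0\,e^{-sq}\prod_{i=1}^{q-1}\ \sup_{B_{\ell_i}(z_i,2r)}e^{-\varphi_{S,\ell_i}}.
$$
Sum over all choices using (6). Since $\sum\ell_i\le kn$ and $C_0C_\eta^{q-1}\le C_\eta^k$, the lemma follows. ∎

## 4. Proof of Theorem 2

Keep $T,\kappa,r_0$ as in Section 3, and write $\beta=\beta_\kappa(T)$.

**Proposition 6.** *Let $A$ be a $T$-invariant set of positive volume such that $(T,m_A)$ is Bernoulli. Let $Q$ be a finite partition of $M$ into sets of diameter at most $r_0$ whose boundaries have volume zero. Let $p$ and $p_S$ be the processes defined by $Q$ for $(T,m_A)$ and $(S,m)$. Then*
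$$
\limsup_{S\to T}\bar d(p_S,p)\le1-m(A)+2\beta .
$$

*Proof.* Write $\mu=m_A$ and $h=h(p)$. We may assume $m(A)>\beta$, since otherwise the bound is at least $1$.

By (1), $\mu(\Lambda_T)>0$. As $\mu$ is ergodic, Birkhoff's theorem gives $\int a_T\,d\mu\ge\kappa$ and $\int b_T\,d\mu\le-\kappa$. So the positive exponents of $\mu$ are exactly those along $E$. Ruelle's inequality gives
$$
h\le h_\mu(T)\le\int\varphi_T\,d\mu.\tag{7}
$$

*Step 1: constants.* Fix $\gamma>0$. By (O1), $p$ is finitely determined. Let $t,\delta$ correspond to $\gamma$, put $\eta=\delta/5$, and take $\mathcal V_\eta,C_\eta$ from Lemma 5.

Let $W\subset Q^n$ be the set of words $w$ such that

* $\big|-\frac1n\log p[w]-h\big|\le\eta/2$, and
* the empirical distribution of the subwords of length $t$ in $w$ is within $\delta/2$, in $\ell^1$, of their distribution under $p$.

By the Shannon–McMillan–Breiman and Birkhoff theorems, $p(W)\to1$ as $n\to\infty$. Write $Q^S_n(x)=(Q(x),\dots,Q(S^{n-1}x))$. Using (7), fix $n$ so large that
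$$
2C_\eta\le e^{\eta n},\qquad 2t/n<\delta/2,\qquad e^{n(h-\eta)}\le|W|\le e^{n(h+\eta)},\tag{8}
$$
$$
\mu\big\{x:Q^T_n(x)\in W,\ \varphi_{T,n}(x)>n(h-\eta/2)\big\}>1-\gamma.\tag{9}
$$

*Step 2: good blocks.* For $S\in\mathcal V_\eta$ let
$$
G=\big\{x\in\Lambda_S\cap S^{-n}\Lambda_S:\ Q_n^S(x)\in W,\ \varphi_{S,n}(x)\ge n(h-\eta)\big\}.
$$
As $S\to T$, we have $\varphi_{S,n}\to\varphi_{T,n}$ uniformly. We also have $m\{Q_n^S\ne Q_n^T\}\to0$, because the boundaries of $Q$ have volume zero. By (1) and (9), every $S$ close enough to $T$ satisfies
$$
m(G)\ge m(A)-2\beta-2\gamma.\tag{10}
$$
Fix such an $S$.

*Step 3: replacing the bad blocks.* Choose $x$ with law $m$. Independently, choose independent uniformly distributed words $\omega_j\in W$, for $j\in\mathbb Z$. Let $X_i=Q(S^ix)$, and define a second sequence $X'$ by
$$
X'_{[jn,(j+1)n)}=\begin{cases}X_{[jn,(j+1)n)}&\text{if }S^{jn}x\in G,\\ \omega_j&\text{otherwise.}\end{cases}
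$$
The law of $(X,X')$ is invariant under the $n$-th power of the shift. The average of its first $n$ shifts is a joining of $p_S$ with a process $q$. Hence
$$
\bar d(p_S,q)\le1-m(G).\tag{11}
$$

*Step 4: a lower bound for entropy.* Fix $w_0,\dots,w_{k-1}\in W$. The sets $Y_j=G\cap\{Q_n^S=w_j\}$ satisfy the hypotheses of Lemma 5 with $s=n(h-\eta)$. Split according to the set $J$ of indices $0\le j<k$ with $S^{jn}x\in G$. By Lemma 5 and (8),
$$
\begin{aligned}
\mathbb P\big(X'_{[0,kn)}=w_0\cdots w_{k-1}\big)
&\le\sum_J m\Big(\bigcap_{j\in J}S^{-jn}Y_j\Big)\,|W|^{-(k-|J|)}\\
&\le2^kC_\eta^k\,e^{2\eta kn}\,e^{-kn(h-\eta)}\\
&\le e^{-kn(h-4\eta)}.
\end{aligned}
$$
Any interval of length $N$ consists of complete blocks and at most $2n$ other positions. So there is a constant $C$, independent of $N$, such that
$$q[w]\le Ce^{-N(h-4\eta)}\quad\text{for every word $w$ of length $N$.}$$
By the Shannon–McMillan–Breiman theorem for stationary processes, $-\frac1N\log q[y_0\cdots y_{N-1}]$ converges almost surely to the entropy of the ergodic component of $y$. Hence almost every ergodic component of $q$ has entropy at least $h-4\eta$.

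*Step 5: finite determination.* Almost every ergodic component $q'$ of $q$ is carried by shifts of concatenations of words of $W$. This has two consequences:

* $h(q')\le\frac1n\log|W|\le h+\eta$;
* the distribution of words of length $t$ under $q'$ is within $\delta/2+2t/n<\delta$ of that under $p$.

Together with Step 4 we get $|h(q')-h|\le4\eta<\delta$, and so $\bar d(q',p)<\gamma$. By convexity, $\bar d(q,p)\le\gamma$. Now (10) and (11) give
$$
\bar d(p_S,p)\le1-m(A)+2\beta+3\gamma .
$$
Since $\gamma$ is arbitrary, the proposition follows. ∎

*Proof of Theorem 2.* Let $T=g^L$, so that $(T,m_A)$ is Bernoulli. Given $\gamma>0$, choose $Q$ as in Proposition 6, and so fine that $g^i$ maps each atom to a set of diameter at most $\gamma$ for $0\le i<L$. Let $g'$ be so close to $g$ that $g'^{\,i}$ is uniformly $\gamma$-close to $g^i$ for these $i$. Put $S=g'^{\,L}$.

An optimal joining of $p_S$ and $p$ lifts, by relatively independent extension, to a joining $\lambda$ of $(S,m)$ and $(T,m_A)$ with
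$$\lambda\{Q(x)\ne Q(y)\}=\bar d(p_S,p).$$
Then $\bar\lambda=\frac1L\sum_{i=0}^{L-1}(g'\times g)^i_*\lambda$ is a joining of $(g',m)$ and $(g,m_A)$. Since $\operatorname{diam}M\le1$,
$$
\int\operatorname{dist}\,d\bar\lambda\le2\gamma+\bar d(p_S,p).
$$
Apply Proposition 6 and let $\gamma\to0$. ∎

## 5. Proof of Theorem 1

Let $\mathcal X$ be either $\mathcal D$ or, when $m$ is the volume of a symplectic form $\omega$, its subspace $\mathrm{Diff}^1_\omega(M)$. Call $f\in\mathcal X$ *approximable* if it satisfies (A1) and (A2), with the maps $g$ in (A2) belonging to $\mathcal X$. By Section 2, Theorem 1 follows from the case $\mathcal X=\mathcal D$ of the next proposition.

**Proposition 7.** *Outside a meagre subset of $\mathcal X$, every approximable $f$ is Bernoulli and satisfies $D((g,m),(f,m))\to0$ as $g\to f$ in $\mathcal X$.*

*Proof.* Let $\mathcal O_\varepsilon$ be the union of all open sets $\mathcal V\subset\mathcal X$ for which there is a Bernoulli system $(g,\mu)$ on $M$ with
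$$
D\big((g',m),(g,\mu)\big)<4\varepsilon\quad\text{for all }g'\in\mathcal V.
$$

We first show that every approximable $f$ lies in the closure of $\mathcal O_\varepsilon$. Let $\chi$ be as in the definition of nonuniformly Anosov, and put $\kappa_L=L\chi/3$. The functions $a_{f^L}/L$ and $b_{f^L}/L$ are uniformly bounded. They converge almost everywhere, to limits that are at least $\chi$ and at most $-\chi$ respectively. By dominated convergence, $\beta_{\kappa_L}(f^L)\to0$.

Fix $L$ such that $\beta_{\kappa_L}(f^L)<\varepsilon$ and $a_{f^L}>b_{f^L}$. Both conditions persist near $f$. Take $g$ and $A$ from (A2), with $g$ arbitrarily close to $f$. The bound in Theorem 2 is then less than $3\varepsilon$, so $g\in\mathcal O_\varepsilon$.

The boundary of an open set is nowhere dense, so $\bigcup_k\partial\mathcal O_{1/k}$ is meagre. Let $f$ be approximable and outside this set. Then $f\in\mathcal O_{1/k}$ for every $k$. By the triangle inequality, $D((g',m),(f,m))<8/k$ for all $g'$ in a neighborhood of $f$. This proves stability.

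There are also Bernoulli systems $(g_k,\mu_k)$, and joinings $\lambda_k$ of $(f,m)$ with them, such that $\int\operatorname{dist}\,d\lambda_k<4/k$. Let $P$ be a finite partition with $m(\partial P)=0$. For every $r>0$,
$$
\lambda_k\{P(x)\ne P(y)\}\le m\{x:\operatorname{dist}(x,\partial P)\le r\}+\frac4{kr}.
$$
Let $k\to\infty$ and then $r\to0$. This shows that the $P$-process of $(f,m)$ is the $\bar d$-limit of the $P$-processes of $(g_k,\mu_k)$. It is finitely determined by (O1) and (O2).

Apply this to an increasing sequence of such partitions with diameters tending to zero. By (O3), $(f,m)$ is Bernoulli. ∎

## 6. Proof of Theorem 3

Let $\mathcal S=\mathrm{Diff}^1_\omega(M)$, and choose the metric so that $m$ is the normalized symplectic volume. Smooth maps are dense in $\mathcal S$ [Z], and smooth volume-preserving Anosov maps are Bernoulli [Bow]. So every Anosov $f\in\mathcal S$ is approximable, and Proposition 7 proves the last assertion of Theorem 3.

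Let $\Pi_f$ be the Pinsker $\sigma$-algebra of $(f,m)$. The Kolmogorov property means that $\Pi_f$ is trivial. We first show that limits of Pinsker-measurable functions are constant along both strong foliations of the limit map. We then construct smooth maps for which all such functions are nearly constant.

### 6.1 Limits of Pinsker algebras

Let $f\in\mathcal D$ be partially hyperbolic, with splitting $E^u\oplus E^c\oplus E^s$ and strong foliations $W^u,W^s$. A measurable function is *essentially $u$-saturated* if its restriction to some set of full volume is constant on each leaf of $W^u$. It is *bi-essentially saturated* if this holds for $W^u$ and also for $W^s$. We use the same terms for sets, through their indicator functions.

Every $\Pi_f$-measurable function is bi-essentially saturated. We recall the standard argument. Let $P$ be a finite partition with piecewise smooth boundary. By Borel–Cantelli, for almost every $x$ and every $y\in W^u(x)$, we have $P(f^{-n}x)=P(f^{-n}y)$ for all large $n$. So sets in the past tail $\sigma$-algebra of $P$ are essentially $u$-saturated. These tails generate $\Pi_f$ as $P$ runs through an increasing generating sequence [R]. The same argument applies to $f^{-1}$, and $\Pi_{f^{-1}}=\Pi_f$.

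Let $\mathcal F$ be an expanding invariant foliation of a diffeomorphism $f$, and let $\nu$ be an invariant probability. A measurable partition $\xi$ is *subordinate* to $\mathcal F$ if $f^{-1}\xi$ refines $\xi$ and, for almost every $x$, the atom $\xi(x)$ is a neighborhood of $x$ in its leaf, of uniformly small diameter. Such partitions exist, and
$$h_\nu(f,\mathcal F)=H_\nu(f^{-1}\xi\mid\xi)$$
does not depend on the choice of $\xi$ (Ledrappier–Strelcyn and Ledrappier–Young; see [Y, §§2–3]). We use two results.

* **(E1)** [Y, Theorem A] If $f_j\to f$ in $C^1$, the invariant measures $\nu_j$ converge weakly to $\nu$, and the expanding foliations $\mathcal F_j$ converge to $\mathcal F$, then $\limsup h_{\nu_j}(f_j,\mathcal F_j)\le h_\nu(f,\mathcal F)$. Convergence of foliations means $C^0$ convergence of foliation boxes with $C^1$ convergence of plaques. It holds for strong unstable foliations.
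* **(E2)** Every partially hyperbolic $f\in\mathcal D$ satisfies $h_m(f,W^u)=\int\log|\det Df|E^u|\,dm$. Indeed, [CYZ, Theorem C] gives this formula for every limit of the empirical measures of Lebesgue almost every point. It therefore holds for almost every ergodic component of $m$, and we integrate.

**Proposition 8.** *Let $f_j\to g$ in $\mathcal D$, with $g$ partially hyperbolic, and let $v\in C(M)$. Every weak $L^2$ limit point $w$ of $\mathbb E(v\mid\Pi_{f_j})$ is bi-essentially saturated for $g$.*

*Proof.* Let $\lambda_j$ be the relatively independent self-joining of $(f_j,m)$ over $\Pi_{f_j}$. Pass to a subsequence so that $\mathbb E(v\mid\Pi_{f_j})\to w$ weakly and $\lambda_j\to\lambda$. Then $\lambda$ is a self-joining of $(g,m)$. For continuous $u$,
$$\int u(x)v(y)\,d\lambda_j=\int u\,\mathbb E(v\mid\Pi_{f_j})\,dm.$$
Passing to the limit gives $w(x)=\mathbb E_\lambda(v(y)\mid x)$.

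Let $\mathcal F_j$ be the foliation of $M\times M$ with leaves $W^u_{f_j}(x)\times\{y\}$. It is expanding for $f_j\times f_j$, and it converges to the corresponding foliation $\mathcal F$ for $g\times g$.

If $\xi_j$ is subordinate to $W^u_{f_j}$, then the partition into sets $\xi_j(x)\times\{y\}$ is subordinate to $\mathcal F_j$. Under $\lambda_j$, the two coordinates are independent given their common Pinsker factor. That factor is $\xi_j$-measurable, because it is essentially $u$-saturated. Hence
$$
h_{\lambda_j}(f_j\times f_j,\mathcal F_j)=H_m(f_j^{-1}\xi_j\mid\xi_j\vee\Pi_{f_j})=h_m(f_j,W^u_{f_j}).
$$
By (E2), the right side converges to $h_m(g,W^u_g)$.

Let $\xi$ be subordinate to $W^u_g$, and regard it as a partition in the first coordinate. Let $\mathcal Y$ be the $\sigma$-algebra of the second coordinate. By (E1),
$$
H_\lambda(g^{-1}\xi\mid\xi\vee\mathcal Y)\ge H_m(g^{-1}\xi\mid\xi).
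$$
The opposite inequality always holds. By invariance and the chain rule,
$$
H_\lambda(g^{-n}\xi\mid\xi\vee\mathcal Y)=H_m(g^{-n}\xi\mid\xi)<\infty\qquad\text{for all }n\ge1.
$$
So $g^{-n}\xi$ and $\mathcal Y$ are independent given $\xi$. The partitions $g^{-n}\xi$ increase to the partition into points. Thus $x$ and $y$ are independent given $\xi(x)$.

By invariance of $\lambda$, they are also independent given $(g^n\xi)(x)$, for each $n$. Hence $w$ is $g^n\xi$-measurable for every $n$. By recurrence and expansion, the atoms $(g^n\xi)(x)$ increase to $W^u_g(x)$ for almost every $x$. Therefore $w$ is essentially $u$-saturated.

The inverse maps have the same Pinsker algebras, so the same argument applies to $W^s$. ∎

### 6.2 Smooth maps with few saturated sets

We use the following results.

**(S1)** For generic $f\in\mathcal S$, either all exponents vanish almost everywhere, or $f$ is Anosov, or $f$ is partially hyperbolic and not Anosov [ACW2]. In the last case, generically, there is a partially hyperbolic splitting with $E^c\neq0$ and the following properties.

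* (a) All exponents along $E^c$ vanish almost everywhere [B]. In particular $E^c$ has no dominated splitting.
* (b) All maps in a neighborhood of $f$ in $\mathcal S$ are accessible [DW].
* (c) There are maps in $\mathcal S$ arbitrarily close to $f$ with a periodic point whose central eigenvalues are simple, nonreal and of modulus one ([CH]; see also the proof of Theorem A in [ABW]).

**(S2)** For a $C^2$ accessible volume-preserving partially hyperbolic map, almost every orbit is dense (Brin; see [BDP]).

**(S3)** Let $g$ be $C^2$, volume-preserving and partially hyperbolic. Consider the subadditive sequence
$$
\Theta_{g,n}=\log\frac{\|Dg^n|E^s\|\,\|Dg^n|E^c\|}{\mathfrak m(Dg^n|E^c)} .
$$
A point $x$ is *forward center bunched* if there are $\tau>0$ and $0=i_0<i_1<\cdots$ such that $i_{k+1}/i_k\to1$ and
$$\Theta_{g,\,i_{k+1}-i_k}(g^{i_k}x)\le-\tau\,(i_{k+1}-i_k)\quad\text{for all }k.$$
It is *backward center bunched* if it is forward center bunched for $g^{-1}$.

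Let $\hat X$ be the set of Lebesgue density points of a bi-essentially saturated set $X$. Then $1_{\hat X}$ is constant on $W^s(x)$ for every forward center bunched $x$, and on $W^u(x)$ for every backward center bunched $x$. This is [ABW, Theorem B], together with the fact, also in [ABW], that these two classes of points are unions of stable and unstable leaves respectively.

**(S4)** There are smooth weakly mixing area-preserving diffeomorphisms of the closed disc that are arbitrarily $C^\infty$-close to the identity and agree with a rotation to infinite order on the boundary [AK, FS].

The use of an Anosov–Katok central disc in the next proof comes from [ABW], where it controls invariant sets. Our sets are not assumed invariant. We therefore add a second disc, made of periodic points, which forces invariance.

**Proposition 9.** *Let $f\in\mathcal S$ satisfy (a), (b) and (c), and let $\varepsilon>0$. Arbitrarily close to $f$ there is a smooth $g\in\mathcal S$ with a set $Z$, of volume greater than $1-\varepsilon$, on which every bi-essentially saturated function is almost everywhere constant.*

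*Proof.* *Step 1: bunched points.* By (a), there is $\chi>0$ with $\lim\Theta_{f,L}/L\le-\chi$ almost everywhere. As in Section 5, we can fix $L$ and $\kappa=L\chi/3$ so that
$$\frac1\kappa\int(\Theta_{g,L}+2\kappa)^+dm<\varepsilon\quad\text{for all $g$ near $f$.}$$
Let $Z_0(g)$ be the set where the Birkhoff averages of $\Theta_{g,L}$ under $g^L$ converge to a limit that is at most $-\kappa$. It is $g^L$-invariant. By the maximal inequality, its volume exceeds $1-\varepsilon$.

Every $x\in Z_0(g)$ is forward center bunched. To see this, let $s_j$ be the Birkhoff sums of $\Theta_{g,L}+\kappa/2$ at $x$. Then $s_j/j$ has a negative limit. So the successive times $0=j_0<j_1<\cdots$ at which $s_j$ reaches a new minimum satisfy $j_{k+1}/j_k\to1$. By subadditivity, we can take $i_k=Lj_k$ and $\tau=\kappa/(2L)$.

*Step 2: two central discs.* By (c) and [Z], there is a smooth map close to $f$ with a periodic point $o$, of period $r$, whose central eigenvalues are simple, nonreal and of modulus one. Here we use that such a point persists under symplectic perturbation.

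Move the central eigenvalues slightly to roots of unity, and linearize the return map near $o$. Both changes are made by a $C^1$-small local perturbation, obtained by cutting off a generating function. We get a smooth $g_1\in\mathcal S$ and Darboux coordinates $(z,c)$ at $o$, with $z=(z^u,z^s)$, such that near the origin
$$
g_1^r(z,c)=(Hz,Rc).
$$
Here $H$ is linear hyperbolic and $R$ has finite order $q$. Put $N=rq$, and choose $c_1\ne0$ near $0$ with exact period $q$ under $R$.

Extend a map from (S4) to the plane by its boundary rotation. Let $\psi$ be the product of $\frac12\dim E^c$ copies of this map. It is weakly mixing on the unit polydisc.

Cut off the generating function of $\mathrm{id}\times\psi$. This gives a compactly supported symplectomorphism that equals $\mathrm{id}\times\psi$ near $\{0\}\times(\text{unit polydisc})$. By the choice of $\psi$, it can be made arbitrarily $C^1$-close to the identity. Conjugate it by a homothety and a translation to get a map $\Phi$ supported in a ball around $(0,c_1)$. Take the ball so small that it misses the orbit of $o$ and is disjoint from its first $N-1$ images under $g_1$.

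Set $g=g_1\circ\Phi$. There are closed polydiscs $D_0,D_1\subset\{z=0\}$, centered at $0$ and $c_1$, such that near $D_i$
$$
g^N(z,c)=(H^qz,\psi_i(c)).
$$
Here $\psi_0$ is the identity. The map $\psi_1$ preserves $D_1$, is weakly mixing on it, and has derivative as close to the identity as we wish.

By uniqueness of dominated splittings, the coordinate splitting along $D_i$ is $E^u\oplus E^c\oplus E^s$. Every point of $D_i$ is backward center bunched, with $(i_k)$ an arithmetic progression. Its local unstable leaf is obtained by varying $z^u$.

The disc $\{(z^u,0,c):z^u\text{ small},\ c\in\operatorname{int}D_i\}$ is transverse to $W^s$. On a small open neighborhood $U_i\subset M$ of the center of $D_i$, define $\pi_i:U_i\to D_i$ by sliding along local stable leaves to this disc and then setting $z^u=0$. Since $g$ is smooth, $W^s$ is absolutely continuous. So the $\pi_i$-preimage of a Lebesgue null subset of $D_i$ has volume zero.

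*Step 3: saturated sets.* Let $\Gamma=g^{NL}$. It is accessible by (b). Let $Z$ be the set of points of $Z_0(g)$ whose $\Gamma$-orbit is dense. This set is $\Gamma$-invariant, and $m(Z)>1-\varepsilon$ by (S2).

Let $X$ be bi-essentially saturated. Then so is $\Gamma^{-j}X$, and its set of density points is $\Gamma^{-j}\hat X$. For $x\in Z\cap U_i$, the leaves $W^s(x)$ and $W^u(\pi_ix)$ meet. Applying (S3) to $\Gamma^{-j}X$ on these two leaves gives
$$
1_{\hat X}(\Gamma^jx)=1_{\hat X}(\Gamma^j\pi_ix)\qquad\text{for }x\in Z\cap U_i,\ j\in\mathbb Z.\tag{12}
$$

Take $i=0$. Since $\Gamma$ fixes $D_0$ pointwise, the right side of (12) does not depend on $j$. Every $\Gamma$-orbit in $Z$ meets $U_0$. Therefore $1_{\hat X}$ is constant along every $\Gamma$-orbit in $Z$.

Now take $i=1$ and average (12) over $j$. The map $\Gamma|D_1=\psi_1^L$ is ergodic, and $\pi_1$ pulls null sets back to null sets. So for almost every $x\in Z\cap U_1$,
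$$
1_{\hat X}(x)=\frac{\operatorname{Leb}_{D_1}(\hat X\cap D_1)}{\operatorname{Leb}_{D_1}(D_1)} .
$$
Every $\Gamma$-orbit in $Z$ meets $U_1$, so this equality holds almost everywhere on $Z$. Thus $1_X$ is almost everywhere constant on $Z$. For functions, apply this to their sublevel sets. ∎

### 6.3 End of the proof

Let $V$ be a countable uniformly dense subset of $\{v\in C(M):|v|\le1,\ \int v\,dm=0\}$. For $v\in V$ and $\varepsilon>0$, let $\mathcal O_{v,\varepsilon}$ be the interior of
$$
\big\{f\in\mathcal S:\|\mathbb E(v\mid\Pi_f)\|_2^2<3\varepsilon\big\}.
$$

Every map $g$ given by Proposition 9 belongs to $\mathcal O_{v,\varepsilon}$. Otherwise there are $f_j\to g$ with
$$\int v\,\mathbb E(v\mid\Pi_{f_j})\,dm=\|\mathbb E(v\mid\Pi_{f_j})\|_2^2\ge3\varepsilon.$$
A weak limit point $w$ of $\mathbb E(v\mid\Pi_{f_j})$ then satisfies $|w|\le1$, $\int w\,dm=0$ and $\int vw\,dm\ge3\varepsilon$. By Propositions 8 and 9, $w$ is almost everywhere constant on $Z$. Hence
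$$
\int_Z|w|\,dm=\Big|\int_Zw\,dm\Big|=\Big|\int_{M\setminus Z}w\,dm\Big|<\varepsilon .
$$
So $\|w\|_1<2\varepsilon$, which contradicts $\int vw\,dm\ge3\varepsilon$.

Thus every $f$ satisfying (a), (b) and (c) lies in the closure of each $\mathcal O_{v,1/k}$. Suppose that such an $f$ lies outside the meagre set $\bigcup_{v,k}\partial\mathcal O_{v,1/k}$. Then it belongs to every $\mathcal O_{v,1/k}$, so $\mathbb E(v\mid\Pi_f)=0$ for all $v\in V$. Hence $\Pi_f$ is trivial.

Together with (S1) and the Anosov case, this proves Theorem 3. ∎
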